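# A wall law for stochastic homogenization: effective Dirichlet data and first-order corrections on smooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the fluctuating Dirichlet problem for a scalar elliptic equation with random coefficients of finite range of dependence, on every smooth bounded domain in dimension $d\ge2$. We identify the effective boundary data and prove the $L^2$ rate $\varepsilon^{1/2-}$, whose exponent is optimal. We also identify the deterministic correction of order $\varepsilon$ that the boundary produces in the ordinary Dirichlet problem. Subtracting it reduces the weak homogenization error from $\varepsilon$ to $\varepsilon^{3/2}$ for $d=3$ and to $\varepsilon^{2-}$ for $d\ge4$. For $d=2,3$ we obtain central limit theorems, with explicit centering, for solutions and for Dirichlet eigenvalues.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded $C^\infty$ domain with **inward** unit normal $n$. Let $a$ be a random field of symmetric matrices satisfying:

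- **(A1)** $I\le a\le\Lambda I$ and $[a]_{C^\alpha}\le\Lambda$, for some $\alpha\in(0,1)$.
- **(A2)** The law of $a$ is invariant under all translations.
- **(A3)** $\mathcal F(A)$ and $\mathcal F(B)$ are independent if $\operatorname{dist}(A,B)\ge1$.

Here $\mathcal F(A)$ is generated by the restriction to $A$ of $a$, and optionally of an auxiliary continuous field that is jointly stationary with $a$.

Write $a^\varepsilon=a(\cdot/\varepsilon)$. Let $\bar a$ be the homogenized matrix and $\phi=(\phi_1,\dots,\phi_d)$ the correctors, so that $\nabla\cdot a(e_i+\nabla\phi_i)=0$. The centered flux and the homogenization commutator [DGO] are
$$j_i=a(e_i+\nabla\phi_i)-\bar ae_i,\qquad \Xi e_i=(a-\bar a)(e_i+\nabla\phi_i).$$
Repeated indices are summed, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb P)$. We write $X=O(\varepsilon^{k-})$ if $\|X\|_p\le C_{p,\eta}\varepsilon^{k-\eta}$ for all $p<\infty$ and $\eta>0$.

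### 1.1 The problem and previous results

The two-scale expansion $\bar u+\varepsilon\phi(x/\varepsilon)\cdot\nabla\bar u$ violates the boundary condition. Correcting it requires solving a Dirichlet problem whose data oscillate on the same scale as the coefficients.

**Periodic coefficients.** Gérard-Varet and Masmoudi [GM] homogenized this problem on uniformly convex domains. Armstrong, Kuusi, Mourrat and Prange [AKMP] and Shen and Zhuge [SZ] obtained nearly sharp rates. First-order eigenvalue corrections are obtained in [MV, Z].

**Random coefficients.** The best results I know of are the following.

- In the whole space, Bella, Fehrman, Fischer and Otto [BFFO] proved a weak error of order $\varepsilon^{3/2}$ for $d=3$, and $\varepsilon^2$ for $d\ge4$ (up to a logarithm for $d=4$). On bounded domains the known bound is of order $\varepsilon$; see the discussion in [BFJR1].
- Bella, Fischer, Josien and Raithel [BFJR1] proved nearly optimal decay of the gradient of the boundary layer in a half-space, for $d\ge3$. They describe the fluctuating Dirichlet problem as "largely unexplored".
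- On curved domains, [WX, BFJR2] give boundary regularity and bounds on boundary correctors, and [WX] gives a Green function expansion.
- Duerinckx [D] proved Gaussian fluctuations of Dirichlet eigenvalues around their expectations.
- Feldman, Kim and Souganidis [FKS] treated random boundary data for operators that do not oscillate.

To my knowledge, neither the effective boundary data on a curved domain nor the order-$\varepsilon$ term of solutions or eigenvalues had been identified for random coefficients.

### 1.2 Results

Let $H=H(y,n)=\{x:(x-y)\cdot n>0\}$. Let $\chi_H=(\chi_{H,i})_i$ be the unique solution with growth $O(|x|^{1/2})$ of
$$\nabla\cdot a(e_i+\nabla\chi_{H,i})=0\ \text{ in }H,\qquad\chi_H=0\ \text{ on }\partial H .$$
Put $\theta_H=\phi-\chi_H$. Let $\rho_s$ be the Gaussian density of standard deviation $s$. Define
$$\omega(y,n)=\frac{n\cdot a(y)n}{n\cdot\bar an}\Big(1+\partial_n(n\cdot\chi_{H(y,n)})(y)\Big),$$
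$$\tau_{ik}(n)=\mathbb E\int_0^\infty(\nabla\theta_{H,i}\cdot a\nabla\theta_{H,k})(tn)\,dt,\qquad H=H(0,n),$$
$$M_{ik}=\lim_{s\to\infty}\mathbb E[(\phi_i-\rho_s*\phi_i)j_k]\in\mathbb R^d,\qquad \ell_i(n)=-\frac{(\tau_{ik}(n)+n\cdot M_{ik})\,n_k}{n\cdot\bar an}.$$
We show below that these objects exist, and that $\ell$ is Hölder continuous with every exponent less than 1.

Let $g(x,y)$, for $x\in\partial\Omega$ and $y\in\mathbb R^d$, be a continuous random function that is stationary in $y$ as a function of the environment. Assume that $\sup_{x,\,|y|\le1}|g(x,y)|$ has all moments. Assume also that for some $\nu>0$ and all $p,\eta$,
$$\sup_x\big\|g(x,0)-\mathbb E[g(x,0)\mid\mathcal F(B_r)]\big\|_p\le C_{p,\eta}\,r^{-\nu+\eta}\qquad(r\ge1).\tag{1.1}$$
Local functions of the environment satisfy (1.1). For $d\ge3$ the correctors satisfy it with $\nu\ge1/2$, by Lemma 4.1.

**Theorem 1 (fluctuating Dirichlet problem).** Put $\bar g(x)=\mathbb E[\omega(0,n(x))\,g(x,0)]$. Let $u_\varepsilon$ be $a^\varepsilon$-harmonic in $\Omega$ with boundary values $g(x,x/\varepsilon)$. Let $\bar u$ be $\bar a$-harmonic with boundary values $\bar g$. With $\nu'=\min\{\nu,1,\frac{d-1}2\}$, for every $x\in\Omega$,
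$$\|u_\varepsilon(x)-\bar u(x)\|_p\le C_{p,\eta}\,\varepsilon^{-\eta}\Big(\varepsilon^{1/2}+\min\Big\{1,\frac{\varepsilon}{\operatorname{dist}(x,\partial\Omega)}\Big\}^{\nu'}\Big).$$
If $\nu\ge1/2$, then $\|u_\varepsilon-\bar u\|_{L^q(\Omega)}=O(\varepsilon^{1/q-})$ for $2\le q<\infty$.

No convexity is assumed. The exponent $1/q$ is optimal: already for $a=I$ and nonconstant Lipschitz stationary data, the error has order one in a layer of width comparable to $\varepsilon$.

We use the following exponents.

| | $d=2$ | $d=3$ | $d\ge4$ |
|---|---|---|---|
| $\beta=\min\{1,d/2-1\}$ | $0$ | $1/2$ | $1$ |
| $\gamma=(1+2\beta)/(2+\beta)$ | $1/2$ | $4/5$ | $1$ |
| $\kappa$ | $1/3$ | $3/4$ | $1$ |

**Theorem 2 (wall law).** Let $\bar u,h\in C^\infty(\overline\Omega)$. Let $u_\varepsilon$, $u^1$ and $\bar v$ solve, in $\Omega$,
$$\nabla\cdot a^\varepsilon\nabla u_\varepsilon=\nabla\cdot\bar a\nabla\bar u,\qquad \nabla\cdot\bar a\nabla u^1=0,\qquad-\nabla\cdot\bar a\nabla\bar v=h,$$
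with boundary values $u_\varepsilon=\bar u$, $u^1=\ell(n)\cdot\nabla\bar u$ and $\bar v=0$. Then
$$\int_\Omega h\,(u_\varepsilon-\bar u-\varepsilon u^1)=-\int_\Omega\nabla\bar v\cdot\Xi(x/\varepsilon)\nabla\bar u+O(\varepsilon^{1+\kappa-}).\tag{1.2}$$
For $d\ge4$ the left side is $O(\varepsilon^{2-})$. For $d=2,3$, the left side divided by $\varepsilon^{d/2}$ is bounded in $L^2(\mathbb P)$ and converges in law to a centered Gaussian of variance
$$\int_\Omega(\nabla\bar v\otimes\nabla\bar u):\mathcal Q(\nabla\bar v\otimes\nabla\bar u),$$
where $\mathcal Q$ is the whole-space covariance tensor in (Q4) below.

Put $S(n)=-(n\cdot\bar an)\,\ell(n)\cdot n$.

**Corollary 3 (eigenvalues).** Let $\lambda$ be a simple Dirichlet eigenvalue of $-\nabla\cdot\bar a\nabla$, with normalized eigenfunction $\psi$. The eigenvalue of $-\nabla\cdot a^\varepsilon\nabla$ with the same index satisfies
$$\lambda_\varepsilon=\lambda+\varepsilon\lambda^1+\int_\Omega\nabla\psi\cdot\Xi(x/\varepsilon)\nabla\psi+O(\varepsilon^{1+\kappa-}),\qquad\lambda^1=\int_{\partial\Omega}S(n)(\partial_n\psi)^2 .$$
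For $d=2,3$, $\varepsilon^{-d/2}(\lambda_\varepsilon-\lambda-\varepsilon\lambda^1)$ converges in law to a centered Gaussian. For $d\ge4$, $\lambda_\varepsilon=\lambda+\varepsilon\lambda^1+O(\varepsilon^{2-})$.

**Corollary 4 (bias of the Dirichlet representative volume).** Define the symmetric matrix $a_L$ by
$$e\cdot a_Le=\min_{w\in H^1_0(L\Omega)}\frac1{|L\Omega|}\int_{L\Omega}(e+\nabla w)\cdot a(e+\nabla w).$$
Then for every $\eta>0$,
$$\mathbb E\,a_L=\bar a+\frac1{L|\Omega|}\int_{\partial\Omega}\tau(n)+O(L^{-1-\gamma+\eta}).$$

**Proposition 5 (the correction does not vanish).** Suppose that $a$ is a nonconstant scalar field times $I$. Then $\tau(n)$ is positive definite and $S(n)+S(-n)>0$ for every $n$. If also $a(-\,\cdot)$ has the law of $a$, then $S>0$, and $\lambda^1>0$ on every domain.

Several of the earlier works allow systems and assume functional inequalities in place of (A3). The results here are for scalar equations under (A1)–(A3). I do not claim that the remainder exponents for $d=2,3$ are sharp.

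### 1.3 Method

The key idea comes from Gérard-Varet's derivation of the Navier wall law at a randomly rough wall [G]. Boundary regularity in the style of Avellaneda and Lin [AL] shows that two environments which agree on a large ball have almost the same boundary layer near its center. Conditional resampling and a dyadic decomposition, which [G] adapts from [VZ], turn this locality into stochastic cancellation. We apply this mechanism to the density of harmonic measure and to the energy density of the boundary layer.

Curvature is handled in two steps. The first is a Poisson kernel expansion modeled on the periodic theory [KLS, AKMP]. Its error is too large for the central limit theorem when $d=3$. The second step glues half-space boundary layers at every scale and uses the fact that the gluing error enters the energy quadratically.

## 2. Quoted results and notation

We use classical elliptic theory [GT] and four whole-space results, valid under (A1)–(A3).

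- **(Q1)** [AKM1, Theorem 1; GO, Corollary 1]. For $s\ge1$, $\|\rho_s*\nabla\phi(0)\|_p+\|\rho_s*j(0)\|_p\le C_ps^{-d/2}$.
- **(Q2)** [GO, Corollary 2]. There are skew matrix fields $\sigma_i$ with $\partial_l\sigma_{ikl}=j_{ik}$ and $-\Delta\sigma_{ikl}=\partial_kj_{il}-\partial_lj_{ik}$. Normalize by $\rho_1*(\phi,\sigma)(0)=0$. Then the $L^2(B_1(x))$ norm of $(\phi,\sigma)$ is bounded in $L^p(\mathbb P)$ by $C_p\log^{1/2}(2+|x|)$.
- **(Q3)** [AKM2, Theorem 3.3]. There is a random variable $\mathcal X$ with all moments and the following property. If $w$ is $a$-harmonic in $B_R$ and $\mathcal X\le r\le R/2$, then $\operatorname{avg}_{B_r}|\nabla w|^2\le CR^{-2}\operatorname{avg}_{B_R}|w|^2$.
- **(Q4)** [GO, Theorem 2]. There is a constant tensor $\mathcal Q$ such that, for matrix fields $\psi\in C_c^\infty$, the variable $\varepsilon^{-d/2}\int\psi:\Xi(\cdot/\varepsilon)$ converges in law to a centered Gaussian of variance $\int\psi:\mathcal Q\psi$.

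For $d\ge3$, (Q1) shows that $\rho_s*\phi(0)$ converges as $s\to\infty$. We subtract the limit from $\phi$. Then $\phi$ is stationary and
$$\|\rho_s*\phi(x)\|_p\le C_ps^{-\beta}.\tag{2.1}$$

We work at the microscopic scale: $L=1/\varepsilon\ge2$ and $U=L\Omega$. Write $\delta=\operatorname{dist}(\cdot,\partial U)$ and $\delta_H=\operatorname{dist}(\cdot,\partial H)$. Unless stated otherwise, points lie in $B_{CL}$ and radii are at most $CL$.

Let $K_R\ge2$ be the least bound for the $C^{1,\alpha}$ norms of $\phi$ and $\sigma$ on unit balls centered in $B_R$, and for the translates of $\mathcal X$ by $\mathbb Z^d\cap B_R$. By (Q2), Schauder estimates and a union bound, $\|K_R\|_p\le C_{p,\eta}R^\eta$. Hence
$$K:=\sup_{R\ge L}(L/R)^{1/4}K_R\quad\text{satisfies}\quad\|K\|_p\le C_{p,\eta}L^\eta .$$

We use two notations. Both are uniform in all spatial parameters.

- $X\lessapprox Y$ means $|X|\le C_\eta K^CL^\eta Y$ almost surely, for every $\eta>0$.
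- $X\prec Y$, or $X=O_\prec(Y)$, means $\|X\|_p\le C_{p,\eta}L^\eta Y$ for all $p,\eta$. Here $Y$ is deterministic.

For deterministic $Y$, the first implies the second. Both absorb powers of $\log L$ and are stable under products and integration.

By (Q3), local boundedness and Schauder estimates, if $w$ is $a$-harmonic in $B_r(x)$ with $r>0$, then
$$|\nabla w(x)|\le CK^Cr^{-1}\operatorname{avg}_{B_r(x)}|w|.\tag{2.2}$$

## 3. Deterministic estimates

For a function $\bar u$, put $W=\bar u+\phi\cdot\nabla\bar u$ and $F=(\phi_ia-\sigma_i)\nabla\partial_i\bar u$. Then
$$a\nabla W-F=\bar a\nabla\bar u+\nabla\cdot(\sigma_i\partial_i\bar u),\qquad\text{so}\qquad\nabla\cdot(a\nabla W-F)=\nabla\cdot\bar a\nabla\bar u.\tag{3.1}$$

If $\nabla\cdot a\nabla\zeta=-\nabla\cdot F$ in a domain $D$ of diameter at most $r$, and $q>d$, then [GT, Theorem 8.16] gives
$$\sup_D|\zeta|\le\sup_{\partial D}|\zeta|+C_qr^{1-d/q}\|F\|_{L^q(D)}.\tag{3.2}$$
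Consequently, if $\nabla\cdot a\nabla u=\nabla\cdot\bar a\nabla\bar u$ in $D$ and $u=\bar u$ on $\partial D$, then
$$\sup_D|u-\bar u|\le C_qK\big(\|\nabla\bar u\|_{L^\infty(D)}+r^{1-d/q}\|\nabla^2\bar u\|_{L^q(D)}\big).\tag{3.3}$$

**Lemma 3.1 (boundary regularity).** Let $D_0$ be $U$ or a half-space, and let $y\in\partial D_0$.

(a) Let $D\subset D_0\cap B_R(y)$ be open and let $w\in C(\overline D)$ be $a$-harmonic. Suppose that $|w(z)|\le m(|z-y|)$ on $\partial D$, with $m$ nondecreasing. Then for $x\in D$ with $|x-y|\le s\le R$,
$$|w(x)|\le CKs\int_s^{4R}m(r)r^{-2}\,dr.$$

(b) Let $w$ be $a$-harmonic in $D_0\cap B_r(y)$ and vanish on $\partial D_0\cap B_r(y)$. Then $\nabla w\lessapprox r^{-1}\operatorname{avg}_{D_0\cap B_r(y)}|w|$ in $D_0\cap B_{r/2}(y)$.

*Proof.* Take an exterior ball $B$ of radius $cr$, tangent at $y$, with $c\le1/3$. Let $\psi_r$ be $a$-harmonic in $2B\setminus\overline B$, equal to $0$ on $\partial B$, and equal to $1$ outside $2B$. It is a supersolution in $D_0$ and equals $1$ outside $B_r(y)$.

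For $r\ge1$, (3.3) gives $\psi_r\le C(K+\operatorname{dist}(\cdot,B))/r$. The boundary Schauder estimate at scale $\min\{1,r\}$ then gives, for every $r$,
$$\psi_r(x)\le CK\operatorname{dist}(x,B)/r\le CK|x-y|/r .$$
The maximum principle gives
$$|w|\le m(s)+\sum_{k\ge0,\ 2^ks<R}m(2^{k+1}s)\,\psi_{2^ks},$$
which proves (a).

For (b), local boundedness and the barrier at the nearest boundary point give
$$w(x)\lessapprox r^{-1}\operatorname{dist}(x,\partial D_0)\operatorname{avg}_{D_0\cap B_r(y)}|w|\quad\text{in }D_0\cap B_{3r/4}(y).$$
Now apply (2.2). ∎

**Construction of $\chi_H$.** Let $\chi^R$ solve the corrector equation in $H\cap B_R(y)$ with zero boundary values. The maximum principle for $\chi^R-\phi$ gives $|\chi^R|\le2K_{CR}$ for $R\ge L$. The barrier at scale $R$, with $K_{CR}$ in place of $K$, gives
$$|\chi^{2R}-\chi^R|(x)\le CK_{CR}^2|x-y|/R\le CK^2(R/L)^{1/2}|x-y|/R.$$
So the dyadic limit exists and is bounded by $CK^2(1+|x|/L)^{1/2}$. The same barrier proves uniqueness in the class $O(|x|^{1/2})$. In particular, $\chi_H$ is covariant under joint translations of $H$ and $a$.

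Schauder estimates and (2.2) give, in $H\cap B_{CL}$,
$$\|\chi_H\|_{C^{1,\alpha}}\lessapprox1,\qquad\chi_H\lessapprox\min\{1,\delta_H\},\qquad\nabla\theta_H\lessapprox(1+\delta_H)^{-1}.\tag{3.4}$$
Taking $L=2+t$ gives $\|\nabla\theta_{H(0,n)}(tn)\|_p\le C_{p,\eta}(1+t)^{-1+\eta}$ for all $t\ge0$. Thus $\tau$ is well defined and bounded.

**Lemma 3.2 (moving the half-space).** Let $H=H(y,n)$ and $H'=H(y',n')$. Suppose that $|n-n'|\le\vartheta$ and $|(y-y')\cdot n'|\le C\vartheta t$. Then
$$\theta_H-\theta_{H'}\lessapprox\vartheta t\log(2+L/t)+t/L\quad\text{in }H\cap H'\cap B_{2t}(y).\tag{3.5}$$
Moreover, for all unit vectors $n,n'$,
$$\|\omega(0,n)-\omega(0,n')\|_p+|\tau(n)-\tau(n')|\le C_{p,\eta}|n-n'|^{1-\eta}.\tag{3.6}$$

*Proof.* The function $\theta_H-\theta_{H'}=\chi_{H'}-\chi_H$ is $a$-harmonic in $H\cap H'$ and is $\lessapprox1$. By (3.4), it is $\lessapprox\vartheta(t+|z-y|)$ at points $z\in\partial(H\cap H')$. Lemma 3.1(a), with $R=CL$ and $m(r)=\vartheta(t+r)+1_{r\ge R}$, gives (3.5).

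For (3.6), take $y=y'=0$, $\vartheta=|n-n'|\le1/4$ and $L=1/\vartheta$. Evaluate (3.5) at $tn$ with $t=\vartheta^{1/\alpha}$, and use the $C^{1,\alpha}$ bound in (3.4). This gives
$$\partial_n\chi_H(0)-(n\cdot n')\,\partial_{n'}\chi_{H'}(0)\lessapprox\vartheta,$$
which proves the claim for $\omega$.

By stationarity along $\partial H'$, $\tau(n')$ equals $n\cdot n'$ times the corresponding integral along the ray $\{tn\}$. On this ray, for $t\le L$, (3.5) and (2.2) give $\nabla\theta_H-\nabla\theta_{H'}\lessapprox\vartheta\log(2+L/t)$. The range $t>L$ contributes $O(L^{-1+\eta})$ to each integral. Together with (3.4), this proves the claim for $\tau$. ∎

## 4. Locality and averaging

This section carries out the mechanism of [G]. For a random variable $Y$ attached to a point $y$, put $Y_r=\mathbb E[Y\mid\mathcal F(B_r(y))]$. We call $Y$ *local with rate $e(r)$* if $Y\prec1$ and $Y-Y_r\prec e(r)$ for $1\le r\le CL$.

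Let $a'$ be a copy of the environment that is conditionally independent given $\mathcal F(B_r(y))$. It has the law of $a$ and equals $a$ on $B_r(y)$. Jensen's inequality and the triangle inequality give
$$\|Y-Y_r\|_p\le\|Y[a]-Y[a']\|_p\le2\|Y-Y_r\|_p .$$
So locality can be checked by comparing two environments. In particular, a product of local variables is local, with the sum of their rates. In such comparisons $K$ means $K[a]+K[a']$.

**Lemma 4.1.** For $a,a'$ as above, the following hold in $B_{r/4}(y)$.

(a) If $y\in\partial H$, then $\nabla\chi_H[a]-\nabla\chi_H[a']\prec r^{-1}$ on $\overline H$.

(b) $\nabla\phi[a]-\nabla\phi[a']\prec r^{-1-\beta}$. If $d\ge3$, then also $\phi[a]-\phi[a']\prec r^{-\beta}$.

*Proof.* The difference $\chi_H[a]-\chi_H[a']$ is $a$-harmonic in $H\cap B_r(y)$, vanishes on $\partial H$, and is $\lessapprox1$. Lemma 3.1(b) gives (a).

The function $w=\phi[a]-\phi[a']$ is $a$-harmonic in $B_r(y)$ and is $\lessapprox1$. By (2.2), it suffices to prove $\sup_{B_{r/2}(y)}|w|\prec r^{-\beta}$. This is immediate for $d=2$.

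Let $d\ge3$ and fix $\eta>0$. We may assume that $s:=rL^{-\eta}\ge1$. Put
$$J=\lceil1/\eta\rceil,\qquad r_k=r\Big(1-\frac k{2J}\Big),\qquad N_k=\sup_{B_{r_k}(y)}|w|.$$
On $B_{r_{k+1/2}}(y)$, estimate (2.2) and the Gaussian tail bound give
$$|w-\rho_s*w|\le CK^CL^{-\eta}N_k+CKL^{-10}.$$
Local boundedness then gives
$$N_{k+1}\le C\operatorname{avg}_{B_r(y)}|\rho_s*w|+CK^CL^{-\eta}N_k+CKL^{-10}.$$
Iterate $J$ times and use (2.1). This yields $N_J\prec s^{-\beta}+L^{-1}\le CL^\eta r^{-\beta}$. Since $\eta$ is arbitrary, (b) follows. ∎

**Lemma 4.2 (averaging).** Let $1\le r_0\le t\le CL$ and $k\in\{d-1,d\}$. Let $\mu$ be a deterministic signed measure with $|\mu|(\mathbb R^d)\le C$, and with $|\mu|(B_r(x))\le C(r/t)^k$ for all $x$ and $r\ge1$. Suppose that $Y(y)-Y_r(y)\prec e(r)$ for $r_0\le r\le t$, uniformly in $y$. Then
$$\int(Y-Y_{r_0})\,d\mu\prec\sum_{r=2^ir_0\le t,\ i\ge0}e(r)\,(r/t)^{k/2}.$$
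If $r_0=1$ and $Y\prec e(1)$, the same bound holds for $\int(Y-\mathbb EY)\,d\mu$.

*Proof.* Let $r_*$ be the largest scale in the sum. Write
$$Y-Y_{r_0}=(Y-Y_{r_*})+\sum_{r<r_*}(Y_{2r}-Y_r).$$
The first term contributes $\prec e(r_*)$.

For each other term, partition space into cubes $Q$ of side $r$. The variables $\int_Q(Y_{2r}-Y_r)\,d\mu$ are centered and are $\prec e(r)|\mu|(Q)$. By (A3), they split into boundedly many families of independent variables. The Marcinkiewicz–Zygmund inequality shows that their sum is
$$\prec e(r)\Big(\sum_Q|\mu|(Q)^2\Big)^{1/2}\le Ce(r)(r/t)^{k/2}.$$
The term $Y_1-\mathbb EY$ is treated in the same way. ∎

## 5. Proof of Theorem 1

Let $G,P$ be the Green function and Poisson kernel of $a$ in $U$, and let $\bar G,\bar P$ be those of $\bar a$. Thus $P(x,y)=(n\cdot a(y)n)\,\partial_{n(y)}G(x,y)$.

**Proposition 5.1.** Let $t=\delta(x)\ge1$, $y\in\partial U$ and $R=|x-y|$. Then
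$$P(x,y)-\omega(y,n(y))\bar P(x,y)\lessapprox R^{-d}(1+tL^{-1/2}).$$

*Proof.* Use coordinates with $y=0$. Put $n=n(0)$, $H=H(0,n)$ and $D=U\cap B_{cR}$, with $c=c(\Omega)$ small.

*Step 1: reduction to a problem in $D$.* Apply (3.3) in $U$ to the solutions with source $f\in L^q(U)$ and zero boundary values. By the constant-coefficient $W^{2,q}$ estimate, they differ by at most $C_qKL^{1-d/q}\|f\|_{L^q}$. By duality,
$$\|G(x,\cdot)-\bar G(x,\cdot)\|_{L^{q'}(U)}\le C_qKL^{1-d/q}.$$
Hölder's inequality, with $q$ close to $d$, gives
$$\operatorname{avg}_D|G(x,\cdot)-\bar G(x,\cdot)|\lessapprox R^{1-d}.$$
If $cR<8$, Lemma 3.1(b) now gives $P\lessapprox1$, and the claim follows. So assume $cR\ge8$.

Put $\bar v=\bar G(x,\cdot)$ and $A=tR^{-d}$. Classical estimates give $|\nabla^k\bar v|\le CAR^{1-k}$ in $D$ for $k=1,2,3$. Let $v$ be $a$-harmonic in $D$ with $v=\bar v$ on $\partial D$. By (3.3), $v-\bar v\lessapprox A\le R^{1-d}$. Lemma 3.1(b) therefore gives
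$$\nabla\big(G(x,\cdot)-v\big)(0)\lessapprox R^{-d}.\tag{5.1}$$

Write $\nabla\bar v(0)=A_0n$ and $\bar v_1(z)=\bar v(z)-A_0\,n\cdot z$. Then
$$v=v_1+A_0(n\cdot z+\chi^D).$$
Here $v_1$ is $a$-harmonic with boundary values $\bar v_1$, and $\chi^D\in H_0^1(D)$ solves $\nabla\cdot a(n+\nabla\chi^D)=0$.

*Step 2: $\nabla v_1(0)\lessapprox A/R$.* We have $|\nabla\bar v_1(z)|\le CA|z|/R$. By (3.1), the function $\zeta=v_1-\bar v_1-\phi\cdot\nabla\bar v_1$ satisfies
$$\nabla\cdot a\nabla\zeta=-\nabla\cdot F,\qquad F\lessapprox A/R,\qquad\zeta(z)\lessapprox A|z|/R\ \text{ on }\partial D.$$
By Lemma 3.1(a), the $a$-harmonic extension of these boundary values is $\lessapprox A/R$ on $D\cap B_2$.

Split $F$ into its restrictions to $B_4$ and to the dyadic annuli $B_{2r}\setminus B_r$, $r\ge4$. By (3.2) with $q$ close to $d$, the $H^1_0(D)$ solution for the piece at scale $r$ is $\lessapprox rA/R$. For an annular piece, this solution is $a$-harmonic in $D\cap B_r$, so Lemma 3.1(b) bounds it by $\lessapprox A/R$ on $D\cap B_2$.

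There are $O(\log L)$ pieces, so $\zeta\lessapprox A/R$ on $D\cap B_2$. On this set, the norms $\|F\|_{C^\alpha}$ and $\|\phi\cdot\nabla\bar v_1\|_{C^{1,\alpha}}$ are also $\lessapprox A/R$. The boundary Schauder estimate proves the claim.

*Step 3: comparison with the half-space.* The maximum principle gives $\chi^D\lessapprox1$. Schauder estimates then give $\chi^D\lessapprox\delta$ in $D\cap B_{cR/2}$. Near $z$, the surfaces $\partial U$ and $\partial H$ are within $C|z|^2/L$ of each other. Hence the $a$-harmonic function $\chi^D-n\cdot\chi_H$ satisfies
$$\chi^D-n\cdot\chi_H\lessapprox\min\{1,|z|^2/L\}+1_{|z|\ge cR/2}\quad\text{on }\partial(D\cap H).$$
Apply Lemma 3.1(a) at the point $sn$, divide by $s$, and let $s\to0$. This gives
$$\partial_n(\chi^D-n\cdot\chi_H)(0)\lessapprox L^{-1/2}+R^{-1}.$$
Combine this with (5.1) and Step 2. Since $\bar P(x,0)=(n\cdot\bar an)A_0$, $|A_0|\le CA$ and $A/R\le R^{-d}$, the proposition follows. ∎

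*Proof of Theorem 1.* Let $u$ and $\bar u$ denote the solutions rescaled to $U$. A union bound gives $\sup_{\partial U}|g(y/L,y)|\prec1$. So the maximum principle covers points with $\delta(x)<1$.

Let $t=\delta(x)\ge1$. Since $\int_{\partial U}|x-y|^{-d}\,dS(y)\le C/t$, Proposition 5.1 gives
$$u(x)=\int_{\partial U}\bar P(x,y)Y(y)\,dS(y)+O_\prec(t^{-1}+L^{-1/2}),\qquad Y(y)=\omega(y,n(y))\,g(y/L,y).$$
By stationarity, $\mathbb EY(y)=\bar g(y/L)$. This function is continuous, by (3.6) and dominated convergence. By Lemma 4.1(a) and (1.1), $Y$ is local with rate $r^{-\min\{1,\nu\}}$.

The probability measure $\bar P(x,\cdot)\,dS$ has density at most $Ct^{1-d}$. Lemma 4.2 with $k=d-1$ gives
$$\int_{\partial U}\bar P(x,\cdot)\,(Y-\mathbb EY)\,dS\prec t^{-\nu'}.$$
This proves the pointwise estimate. The $L^q(\Omega)$ estimate follows by integration. ∎

## 6. The energy of the boundary layer

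For $d\ge3$, put $\bar\theta(n)=\mathbb E[\omega(0,n)\phi(0)]$. For $d=2$, put $\bar\theta=0$. By (3.6), $\bar\theta$ is Hölder continuous with every exponent less than 1.

**Lemma 6.1.** In a half-space $H$ with normal $n$,
$$\theta_H-\bar\theta(n)\prec(1+\delta_H)^{-\beta},\qquad\nabla\theta_H\prec(1+\delta_H)^{-1-\beta}.$$

*Proof.* The second bound follows from the first, (2.2) and (3.4). The first bound follows from (3.4) if $d=2$ or $\delta_H\le2$.

In the remaining case, stationarity reduces the claim to the point $tn$ in $H=H(0,n)$, with $t\ge2$. We take $L=t^4$ and $\Omega=B_1(n)$, so that $U\subset H$ is a ball tangent to $\partial H$ at $0$. Let $u$ be $a$-harmonic in $U$ with boundary values $\phi$.

On $\partial U$ we have $u-\theta_H=\chi_H\lessapprox\min\{1,|z|^2/L\}$. Lemma 3.1(a) gives $(u-\theta_H)(tn)\lessapprox tL^{-1/2}=t^{-1}$.

By Lemma 4.1(b), Theorem 1 applies to $g=\phi$ with $\nu=\beta$, uniformly in $n$. It gives $u(tn)-\bar u(tn)\prec t^{-\beta}$. Finally,
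$$|\bar u(tn)-\bar\theta(n)|\le C\int_{\partial U}\bar P(tn,z)(|z|/L)^{1/2}\,dS(z)\le C(t/L)^{1/2}.$$
Thus $\|\theta_H(tn)-\bar\theta(n)\|_p\le C_{p,\eta}t^{-\beta+\eta}$. ∎

Write $[v,w]=\int_U\nabla v\cdot a\nabla w$.

**Proposition 6.2.** Let $b,b'$ be smooth deterministic vector fields on $\overline U$ with $|b|+L|\nabla b|\le C$, and likewise for $b'$. Let $\Theta,\Theta'$ be $a$-harmonic in $U$ with boundary values $\phi\cdot b$ and $\phi\cdot b'$. Then
$$[\Theta,\Theta']=\int_{\partial U}b\cdot\tau(n)b'+O_\prec(L^{d-1-\gamma}).$$

*Proof.* For $z\in\partial U$, put $H_z=H(z,n(z))$ and $w_z=b(z)\cdot\theta_{H_z}$. The function $w_z$ is $a$-harmonic in $H_z$. Let $\pi$ be the nearest-point projection onto $\partial U$ in the collar $\{\delta<cL\}$, with $c$ small. Throughout, $t=\delta(x)$, and $\nabla w_{\pi(x)}$ means $\nabla w_z$ evaluated at $z=\pi(x)$.

Define
$$m(t)=t/L+\min\{t^2/L,\ t^{-\beta}\}.$$
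Splitting the integrals at $t=L^{1/(2+\beta)}$ gives
$$\int_0^{cL}\Big(\frac{m(t)^2}{t^2}+\frac{m(t)}{t\,(1+t)^{1+\beta}}\Big)dt\le CL^{-\gamma}\log L.\tag{6.1}$$

*Step 1: neighboring layers are close.* Suppose that $|z-\pi(x)|\le t$. Points of $B_{t/2}(x)$ then lie in $H_z$, at distance comparable to $t$ from $\partial H_z$. The half-spaces $H_{\pi(x)}$ and $H_z$ satisfy the hypotheses of Lemma 3.2 with $\vartheta=Ct/L$. Hence $w_z-w_{\pi(x)}\lessapprox(t+t^2)/L$ on $B_{t/2}(x)$.

Lemma 6.1 and the Hölder continuity of $\bar\theta$ give a second bound, $w_z-w_{\pi(x)}\prec t^{-\beta}+t/L$. Taking the better of the two and using (2.2), we obtain
$$w_z(x)-w_{\pi(x)}(x)\prec m(t),\qquad\nabla w_z(x)-\nabla w_{\pi(x)}(x)\prec m(t)/t.\tag{6.2}$$

*Step 2: gluing.* Let $k(x,z)$ be a smooth nonnegative bump function of $|z-\pi(x)|/t$, supported in $|z-\pi(x)|\le t$ and normalized by $\int_{\partial U}k\,dS(z)=1$. Then
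$$\int\nabla_xk\,dS=0,\qquad\int|\nabla_xk|\,dS\le C/t.$$
Let $\xi$ be a cutoff supported in the collar, equal to $1$ for $\delta\le cL/2$, with $|\nabla\xi|\le C/L$. Put
$$\tilde\Theta=\xi\int k\,w_z\,dS(z),\qquad X=\xi\int k\,\nabla w_z\,dS(z),\qquad X_0(x)=\xi(x)\nabla w_{\pi(x)}(x).$$
Since $a\nabla w_z$ is divergence free,
$$\nabla\tilde\Theta-X=\nabla\xi\int k\,w_z\,dS+\xi\int\nabla_xk\,(w_z-w_{\pi(x)})\,dS,$$
$$\nabla\cdot aX=\nabla\xi\cdot\int k\,a\nabla w_z\,dS+\xi\int\nabla_xk\cdot a(\nabla w_z-\nabla w_{\pi(x)})\,dS.$$
By (3.4) and (6.2),
$$|\nabla\tilde\Theta-X|+|X-X_0|+t\,|\nabla\cdot aX|\prec m(t)/t.\tag{6.3}$$

By (3.4) and the almost sure bound in Step 1, $\tilde\Theta$ is Lipschitz and has boundary values $\phi\cdot b$. So $E=\tilde\Theta-\Theta$ belongs to $H_0^1(U)$, and
$$[E,E]=[E,\tilde\Theta]=\int\nabla E\cdot a(\nabla\tilde\Theta-X)-\int E\,\nabla\cdot aX.$$
Hardy's inequality $\|E/\delta\|_{L^2}\le C\|\nabla E\|_{L^2}$, together with (6.3) and (6.1), gives $[E,E]\prec L^{d-1-\gamma}$.

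Define the primed objects in the same way. Since $a$-harmonic functions are orthogonal to $H^1_0(U)$,
$$[\Theta,\Theta']=[\tilde\Theta,\tilde\Theta']-[E,E'].$$
Lemma 6.1 gives $X_0\prec(1+t)^{-1-\beta}$. Using (6.3) and (6.1) again,
$$[\Theta,\Theta']=\int_UX_0\cdot aX_0'+O_\prec(L^{d-1-\gamma}).$$

*Step 3: averaging along the boundary.* Use coordinates $x=z+tn(z)$. The Jacobian multiplied by $\xi^2$, and extended by zero for $t\ge cL$, equals $1+O(\min\{1,t/L\})$. By the decay of $\nabla\theta_{H_z}$,
$$\int_UX_0\cdot aX_0'=\int_{\partial U}b\cdot T(z)b'\,dS+O_\prec(L^{d-2}),$$
where
$$T_{ik}(z)=\int_0^\infty(\nabla\theta_{H_z,i}\cdot a\nabla\theta_{H_z,k})(z+tn(z))\,dt.$$
By stationarity, $\mathbb ET(z)=\tau(n(z))$.

Resample the environment outside $B_r(z)$. By Lemma 4.1, the integrand changes by $\prec r^{-1}(1+t)^{-1}$ for $t<r/4$. The range $t\ge r/4$ contributes $\prec r^{-1}$. So $T$ is local with rate $r^{-1}$. Lemma 4.2 gives
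$$\int_{\partial U}b\cdot(T-\mathbb ET)b'\prec L^{d-1-\min\{1,(d-1)/2\}}\le L^{d-1-\gamma}.\qquad∎$$

## 7. Two whole-space averages

**Lemma 7.1.** The limit defining $M_{ik}$ exists. If $\psi$ is deterministic and $|\psi|+L|\nabla\psi|\le C$ on $\overline U$, then
$$\int_U\psi\,(\phi_ij_k-M_{ik})\prec L^{d-\kappa},\qquad\int_{\partial U}\psi\,n\cdot(\phi_ij_k-M_{ik})\prec L^{d-1-\kappa}.$$

*Proof.* Let $1\le s\le L$, and let $f$ be a random $C^1$ function with $f\prec1$ and $\nabla f\prec L^{-1}+s^{-1-\beta}$. Recall that $j_k=\nabla\cdot\sigma_k$. Skew symmetry gives $\int_{\partial U}n\cdot\big(\nabla\cdot(f\sigma_k)\big)=0$. Integrating by parts in $U$ and on $\partial U$, we get
$$L^{-d}\Big|\int_Ufj_k\Big|+L^{1-d}\Big|\int_{\partial U}f\,n\cdot j_k\Big|\prec L^{-1}+s^{-1-\beta}.\tag{7.1}$$

Put $\phi^s=\phi-\rho_s*\phi$. This field is stationary in every dimension. Let $M^s_{ik}=\mathbb E[\phi_i^sj_k]$.

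For $s\le s'\le2s$, apply (7.1) with $L=s^2$ and $f=\phi_i^{s'}-\phi_i^s$, which is admissible by (Q1). Taking expectations gives $|M^{s'}-M^s|\le C_\eta s^{-1-\beta+\eta}$. So $M$ exists, and $|M-M^s|$ obeys the same bound.

Estimate (7.1) also controls the contribution of $f=\psi\,\rho_s*\phi_i$. It remains to average $\phi_i^sj_k-M_{ik}^s$.

We claim that $\phi^s$ is local with rate
$$e(r)=r^{-\beta}\min\{1,s/r\}.$$
For $r\le sL^\eta$, this holds up to a factor $L^{2\eta}$, by Lemma 4.1(b) and (2.1) if $d\ge3$, and by boundedness if $d=2$. For $r>sL^\eta$, put $w=\phi[a]-\phi[a']$. The gradient bound in Lemma 4.1(b) and the Gaussian tail bound give $w-\rho_s*w\prec sr^{-1-\beta}$ at the center of the ball. This proves the claim.

The flux $j_k$ is local with rate $r^{-1-\beta}\le e(r)$. Apply Lemma 4.2, with exponent $d-1$, to both the normalized volume measure and the normalized surface measure. The total normalized error is
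$$\prec L^{-1}+s^{-1-\beta}+\sum_{r\le L\ \text{dyadic}}e(r)(r/L)^{(d-1)/2}.$$
Up to a logarithm, the sum is at most $(s/L)^{1/2}$ for $d=2$, $s^{1/2}/L$ for $d=3$, and $1/L$ for $d\ge4$. Choose $s=L^{1/3}$ if $d=2$, and $s=L^{1/2}$ otherwise. ∎

The next lemma is needed because the test function in (1.2) jumps across $\partial\Omega$.

**Lemma 7.2.** Let $\psi\in L^1\cap L^\infty\cap BV(\mathbb R^d)$, and let $\Xi$ denote one entry of the commutator.

(a) If $d\ge4$, then $L^{-d}\int\psi(x/L)\,\Xi\prec L^{-2}$.

(b) If $d=2,3$, then $J_L(\psi)=L^{-d/2}\int\psi(x/L)\,\Xi$ satisfies $\limsup_{L\to\infty}\|J_L(\psi)\|_2\le C\|\psi\|_{L^2}$. Consequently, (Q4) holds for matrix fields with entries in this class.

*Proof.* The field $\Xi$ is stationary, centered, and local with rate $r^{-1-\beta}$. Lemma 4.2 with exponent $d$ proves (a). For $d\le3$ we have $1+\beta=d/2$, and the same lemma gives, for deterministic $f$ and $1\le t\le L$,
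$$\int f\,\Xi\prec t^{d/2}\qquad\text{if }|f|\le C\text{ and }\int|f|\le Ct^d.\tag{7.2}$$

Let $s=L^{1/2}$, and let $Y$ be the mollification of $\Xi$ by a standard even mollifier supported in $B_s$. By (7.2), $Y\prec s^{-d/2}$. Since $\psi\in BV$, (7.2) with $t^d=sL^{d-1}$ shows that replacing $\Xi$ by $Y$ changes $J_L(\psi)$ by $\prec(s/L)^{1/2}$.

We next use an identity from [GO]. Where $a=a'$, the function $w=\phi_i[a]-\phi_i[a']$ is $a$-harmonic, and
$$e_k\cdot(\Xi[a]-\Xi[a'])e_i=(j_k-a\nabla\phi_k)\cdot\nabla w=-\nabla\cdot\big((\phi_ka+\sigma_k)\nabla w\big).$$
Moving the divergence onto the mollifier and using Lemma 4.1(b) gives
$$Y-Y_r\prec s^{-1}r^{-d/2}\qquad(r\ge4s).$$
By Lemma 4.2, replacing $Y$ by $Y_{4s}$ changes $J_L(\psi)$ by $\prec s^{-1}$.

The field $Y_{4s}$ is stationary and centered. Its covariance $c_L$ is supported in $B_{10s}$ and satisfies $\int|c_L|\le C_\eta L^\eta$. Put $Q_L=\int c_L$. Since $\psi\in BV\cap L^\infty$,
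$$\mathbb E\Big(L^{-d/2}\int\psi(x/L)\,Y_{4s}\Big)^2=Q_L\|\psi\|_{L^2}^2+O(L^\eta s/L).$$
The number $Q_L$ does not depend on $\psi$. Taking $\psi=\rho_1$ and using (Q1) shows that $Q_L$ is bounded. This proves the inequality in (b). The extension of (Q4) follows by approximating $\psi$ in $L^2$ by functions in $C^\infty_c$. ∎

## 8. Proof of Theorem 2 and its consequences

*Proof of Theorem 2.* Replace $\bar u,\bar v,u_\varepsilon,h$ by
$$L\bar u(\cdot/L),\qquad L\bar v(\cdot/L),\qquad u=Lu_\varepsilon(\cdot/L),\qquad L^{-1}h(\cdot/L).$$
Then $|\nabla^k\bar u|+|\nabla^k\bar v|\le C_kL^{1-k}$. The quantity $I=\int_Uh(u-\bar u)$ equals $L^d$ times its macroscopic counterpart. In this proof, $\simeq$ means equality up to $O_\prec(L^{d-2})$.

Let $W,F$ be as in (3.1), and let $V,F'$ be the corresponding objects for $\bar v$. Let $\Theta,\Theta'$ be as in Proposition 6.2, with $b=\nabla\bar u$ and $b'=\nabla\bar v$. Then $F,F'\lessapprox L^{-1}$. The maximum principle, (2.2) and Schauder estimates give $\nabla\Theta,\nabla\Theta'\lessapprox(1+\delta)^{-1}$.

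Let $v\in H_0^1(U)$ solve $-\nabla\cdot a\nabla v=h$. Write
$$u=W-\Theta+\zeta,\qquad v=V-\Theta'+\zeta'.$$
Then $\zeta\in H_0^1(U)$ solves $\nabla\cdot a\nabla\zeta=-\nabla\cdot F$, and likewise for $\zeta'$. Hence $[\zeta,\zeta]+[\zeta',\zeta']\lessapprox L^{d-2}$.

*Step 1: isolating the boundary layer energy.* Since $V-\Theta'\in H_0^1(U)$,
$$\int h\zeta=[v,\zeta]\simeq[V-\Theta',\zeta]=-\int F\cdot\nabla(V-\Theta')\simeq-\int F\cdot\nabla V.$$
By (3.1), $h=-\nabla\cdot(a\nabla V-F')$. Also $[V,\Theta]=[\Theta',\Theta]$. Integrating by parts, with $n$ the inward normal,
$$\int h\Theta\simeq[\Theta,\Theta']+\int_{\partial U}(\phi\cdot\nabla\bar u)\;n\cdot(\bar a\nabla\bar v+j_k\partial_k\bar v).$$
Similarly,
$$\int h\,\phi\cdot\nabla\bar u=\int\bar a\nabla\bar v\cdot\nabla(\phi\cdot\nabla\bar u)+\int_{\partial U}(\phi\cdot\nabla\bar u)\;n\cdot\bar a\nabla\bar v.$$
Since $u-\bar u=\phi\cdot\nabla\bar u-\Theta+\zeta$, these identities give
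$$I\simeq\int\bar a\nabla\bar v\cdot\nabla(\phi\cdot\nabla\bar u)-\int F\cdot\nabla V-[\Theta,\Theta']-\int_{\partial U}\partial_i\bar u\,\partial_k\bar v\;n\cdot\phi_ij_k.\tag{8.1}$$

*Step 2: the bulk terms.* The first part of $F$ contributes
$$\int\phi_i\nabla\partial_i\bar u\cdot a\nabla V\simeq\int\phi_i\nabla\partial_i\bar u\cdot(\bar a\nabla\bar v+j_k\partial_k\bar v).$$
For the second part, note that $\nabla\cdot(\sigma_i\nabla\partial_i\bar u)=-j_i\cdot\nabla\partial_i\bar u$, and that $V\lessapprox1$ on $\partial U$. Thus
$$\int\sigma_i\nabla\partial_i\bar u\cdot\nabla V\simeq\int Vj_i\cdot\nabla\partial_i\bar u=-\int\partial_i\bar u\,j_i\cdot\nabla\bar v+\int\partial_k\bar v\,\phi_kj_i\cdot\nabla\partial_i\bar u.$$
The last equality uses $\nabla\cdot j_i=0$ and $\bar v|_{\partial U}=0$. Since $j_i-\bar a\nabla\phi_i=\Xi e_i$, formula (8.1) becomes
$$I\simeq-\int\nabla\bar v\cdot\Xi\nabla\bar u+\int\partial_k\bar v\,(\phi_kj_i-\phi_ij_k)\cdot\nabla\partial_i\bar u-[\Theta,\Theta']-\int_{\partial U}\partial_i\bar u\,\partial_k\bar v\;n\cdot\phi_ij_k.$$

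*Step 3: averaging.* By Lemma 7.1, the second term equals, up to $O_\prec(L^{d-1-\kappa})$,
$$\int\partial_k\bar v\,(M_{ki}-M_{ik})\cdot\nabla\partial_i\bar u=-\int\bar v\,(M_{ki}-M_{ik})\cdot\nabla\partial_i\partial_k\bar u=0.$$
Apply Proposition 6.2 to the third term and Lemma 7.1 to the fourth. Since $\kappa\le\gamma\le1$,
$$I=-\int_U\nabla\bar v\cdot\Xi\nabla\bar u-\int_{\partial U}(\tau_{ik}(n)+n\cdot M_{ik})\,\partial_i\bar u\,\partial_k\bar v+O_\prec(L^{d-1-\kappa}).$$

On the boundary, $\nabla\bar v=n\,\partial_n\bar v$. After division by $L^d$, the boundary term with its sign is, in macroscopic variables,
$$\varepsilon\int_{\partial\Omega}(\ell(n)\cdot\nabla\bar u)\;n\cdot\bar a\nabla\bar v=\varepsilon\int_\Omega hu^1.$$
This proves (1.2). The remaining statements follow from Lemma 7.2 applied to $1_\Omega\,\nabla\bar v\otimes\nabla\bar u$, because $1+\kappa>d/2$ for $d=2,3$. ∎

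*Proof of Corollary 3.* Let $T_\varepsilon$ and $T_0$ be the inverses of the two Dirichlet operators. By (3.3) and the $W^{2,q}$ estimate, $\|T_\varepsilon-T_0\|_{L^\infty\to L^\infty}\lessapprox\varepsilon$. By symmetry and interpolation, the same bound holds on $L^2$.

First-order perturbation theory for a simple isolated eigenvalue gives
$$\lambda_\varepsilon^{-1}=\lambda^{-1}+\langle\psi,(T_\varepsilon-T_0)\psi\rangle+O(\|T_\varepsilon-T_0\|_{L^2\to L^2}^2).$$
This estimate is trivial when the operator norm is not small. By ellipticity, $\lambda_\varepsilon$ is bounded above and below by positive constants, so we may invert it. Now apply Theorem 2 with $h=\psi$ and $\bar u=\bar v=\psi/\lambda$. ∎

*Proof of Corollary 4.* Put $w=e\cdot(x+\phi)$, and let $\Theta$ correspond to $b=e$ in Proposition 6.2. The minimal energy is
$$[w-\Theta,w-\Theta]=[w,w]-2[w,e\cdot\phi]+[\Theta,\Theta],$$
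because $w$ is $a$-harmonic and $\Theta-e\cdot\phi\in H_0^1(U)$. The corrector equation in probability gives $\mathbb E[w,e\cdot\phi]=0$ and $\mathbb E[w,w]=|U|\,e\cdot\bar ae$. Proposition 6.2 evaluates the last term. ∎

*Proof of Proposition 5.* The matrix $\tau(n)$ is positive semidefinite. Suppose that $e\cdot\tau(n)e=0$ for some $e\ne0$. By tangential stationarity, $e\cdot\theta_H$ is almost surely constant in $H$. So the tangential gradient of $e\cdot\phi$ vanishes on $\partial H$. By stationarity and continuity, it vanishes everywhere.

Thus $\nabla(e\cdot\phi)$ is invariant under tangential translations. These translations are ergodic by (A3), so $\nabla(e\cdot\phi)$ equals its mean, which is zero. Hence $\nabla\cdot(ae)=0$. The scalar field $a$ is therefore constant in the direction $e$. By ergodicity again it is constant, a contradiction.

The contribution of $M$ to $S(n)$ is odd in $n$, so
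$$S(n)+S(-n)=n\cdot(\tau(n)+\tau(-n))\,n>0.$$
Under $a\mapsto a(-\,\cdot)$, the variable $\phi^s(0)$ changes sign and $j(0)$ does not. For a symmetric law this gives $M=0$, so $S(n)=n\cdot\tau(n)n>0$. Finally, $\partial_n\psi\not\equiv0$ by Rellich's identity, so $\lambda^1>0$. ∎
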